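\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Hd}{\mathcal H^d_\infty}
\newcommand{\cR}{\mathcal R}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}

\title{Quantitative unique continuation and observability on sets of dimension greater than $N-1$ for non-autonomous diffusion equations in $\mathbb R^N$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a H\"older estimate of unique continuation at one time, and an observability inequality, for diffusion equations in $\R^N$ whose coefficients all depend on space and time. The diffusion matrix is Lipschitz in space and $\frac12$-H\"older in time, and the drift and the potential are bounded. The observation is made on an equidistributed set of any dimension $d>N-1$, which may move with time. The threshold $N-1$ is sharp, and so is the form $e^{C/T}$ of the cost in small time. The proof combines a Carleman estimate, a parabolic simplex lemma and an induction on scales.
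\end{abstract}

\noindent\textbf{Keywords.} Unique continuation, Observability, Hausdorff content, Time-dependent coefficients.

\medskip
\noindent\textbf{2020 AMS Subject Classifications.} 35B60, 35K10, 93B07, 28A78.

\tableofcontents

\section{Introduction}

Fix an integer $N\ge1$ and a time $T>0$. We study the equation
\begin{equation}\label{eq}
\begin{cases}
\partial_tu-\dv(A(x,t)\nabla u)+b(x,t)\cdot\nabla u+V(x,t)u=0&\text{in }\R^N\times(0,T),\\
u(\cdot,0)=u_0\in L^2(\R^N).
\end{cases}
\end{equation}
All functions are real valued, and $b$ and $V$ are bounded and measurable. The matrix $A$ is symmetric and, for some $\lambda\ge1$,
\begin{equation}\label{hyp}
\lambda^{-1}I\le A(x,t)\le\lambda I,\qquad
\|A(x,t)-A(y,s)\|\le\lambda\big(|x-y|+|t-s|^{1/2}\big),
\end{equation}
where matrices carry the operator norm. Put
\[
\Theta:=1+\|b\|_\infty^2+\|V\|_\infty^{2/3},\qquad \kappa:=\|b\|_\infty^2+\|V\|_\infty .
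\]
Problem \eqref{eq} has exactly one solution in $C([0,T];L^2)\cap L^2(0,T;H^1)$. It is continuous for $t>0$, and the energy identity gives
\begin{equation}\label{energy}
\|u(t)\|_{L^2(\R^N)}\le e^{\lambda\kappa(t-s)}\|u(s)\|_{L^2(\R^N)},\qquad 0\le s\le t\le T.
\end{equation}

We write $B_r(x)$ for open balls of $\R^N$, and $B_r=B_r(0)$. The $d$-dimensional Hausdorff content of a set $S$ is
\[
\Hd(S):=\inf\Big\{\sum_k(\diam S_k)^d:\ S\subset\bigcup_kS_k\Big\}.
\]
A Borel measure $\mu$ on $\R^N$ will be called \emph{$(d,R,\rho)$-equidistributed} if
\begin{equation}\label{equi}
\mu(B_r(x))\le r^d\quad\text{and}\quad\mu(B_R(x))\ge\rho\qquad\text{for all }x\in\R^N,\ 0<r\le1 .
\end{equation}

\subsection{Main results}

\begin{theorem}\label{thm1}
Let $N-1<d\le N$ and $R,\rho>0$. There are $C>0$ and $\sigma\in(0,1)$, depending only on $N,\lambda,d,R,\rho$, such that for every $(d,R,\rho)$-equidistributed measure $\mu$ and every solution of \eqref{eq},
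\[
\|u(T)\|_{L^2(\R^N)}\le e^{C(\frac1T+\Theta+\kappa T)}\,\|u(T)\|_{L^2(\mu)}^{\sigma}\,\|u_0\|_{L^2(\R^N)}^{1-\sigma}.
\]
\end{theorem}

\begin{theorem}\label{thm2}
Let $d,R,\rho$ be as above and let $E\subset(0,T)$ have Lebesgue measure $|E|>0$. Let $\mu_t$, $t\in E$, be $(d,R,\rho)$-equidistributed measures such that $t\mapsto\mu_t(S)$ is measurable for each Borel set $S$. Then every solution of \eqref{eq} satisfies
\[
\|u(T)\|_{L^2(\R^N)}\le e^{C(\frac1{|E|}+\Theta+\kappa T)}\int_E\|u(t)\|_{L^2(\mu_t)}\,dt,
\]
with $C=C(N,\lambda,d,R,\rho)$.
\end{theorem}

Both theorems come from a local estimate, Theorem \ref{local}, which holds for solutions defined only in a cylinder.

\begin{remark}
If $\omega$ is thick, that is, $\inf_x|\omega\cap B_R(x)|>0$ for some $R$, then $|B_1|^{-1}\mathbf 1_\omega\,dx$ is equidistributed with $d=N$. Taking also $A=A(x)$, $b=0$ and $V=0$, one recovers the two theorems of Duan, Yu and Zhang \cite{DYZ}. For $d<N$ the observation set may be Lebesgue null. For instance, by Frostman's lemma, $S+\mathbb Z^N$ carries an equidistributed measure with $d>N-1$ whenever $S$ is a compact set of Hausdorff dimension greater than $N-1$.
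\end{remark}

\begin{remark}
Both theorems fail for $d=N-1$, even for the heat equation. Let $\mu$ be a small multiple of surface measure on $\{x_1\in\pi\mathbb Z\}$, and consider the caloric functions
\[
u_n(x,t)=\Big(\frac ns\Big)^{N/2}\exp\Big(-\frac{nt}s-\frac{|x|^2}{4s}\Big)\sin\frac{nx_1}s,\qquad s=n+t .
\]
On the support of $\mu$ we have $|\sin(nx_1/s)|\le T|x_1|/n$. Hence, as $n\to\infty$ and uniformly on $[0,T]$, $\|u_n(t)\|^2_{L^2(\mu)}=O(n^{N/2-1})$, whereas $\|u_n(t)\|^2_{L^2(\R^N)}$ is comparable to $n^{N/2}$.
\end{remark}

\begin{remark}
For $E=(0,T)$ the small-time cost is $e^{C/T}$. This rate is optimal when the observation misses a fixed ball, as a heat kernel centered in that ball shows. For $N\ge3$, Lipschitz continuity in $x$ cannot be relaxed to H\"older continuity of any order less than one, because compactly supported eigenfunctions then exist \cite{Fi}. On the other hand, the proof uses compactness and gives no explicit dependence of $C$ and $\sigma$ on $N$ and $d$.
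\end{remark}

\subsection{Motivation and novelty}

The heat equation on $\R^N$ is observable from a measurable set exactly when the set is thick \cite{EV,WWZZ}. The proofs rely on analyticity, as does the earlier result \cite{AEWZ} on bounded domains. For Lipschitz coefficients that do not depend on time, one can add a variable and apply the elliptic theorem of Logunov and Malinnikova \cite{LM}. This was done by Burq and Moyano \cite{BM}, by Duan, Yu and Zhang \cite{DYZ}, and, with a potential $V(x)$, by Le Balc'h and Martin \cite{LBM}. That method reaches sets of dimension $N-\delta$ for some small $\delta>0$. The whole range $d>N-1$ was obtained for the Laplacian by Green, Le Balc'h, Martin and Orsoni \cite{GLMO}. Logarithmic refinements of it are due to Huang, Wang and Wang \cite{HWW} and, for analytic $A(x)$, to Xie \cite{Xie}.

The elliptic reduction is unavailable when the coefficients depend on time. Under \eqref{hyp}, propagation of smallness from a \emph{ball} at one time is known from Escauriaza, Fern\'andez and Vessella \cite{EFV}. Observability from equidistributed balls with a potential $V(x,t)$ is proved in \cite{DWZ}. Measurable sets were reached only recently, by Zhu \cite{Zhu} for $N=1$ and by Wang and Zhang \cite{WZ} for all $N$.

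The paper \cite{WZ} is the closest to the present one. It treats $A=I$, $b=0$ and bounded $V(x,t)$, with sets of positive measure in bounded domains and moving thick sets in $\R^N$. The one-time estimate behind it has the form
\[
\|u(t)\|_{L^2}\le Ce^{C\Lambda^{3/2}}\|u(t)\|_{L^2(\omega)},\qquad
\Lambda\approx1+\frac1{t-s}+\log^+\frac{\|u(s)\|_{L^2}}{\|u(t)\|_{L^2}} .
\]
A H\"older inequality corresponds to the exponent $1$ in place of $3/2$.

Theorems \ref{thm1} and \ref{thm2} go beyond these results in three ways.
\begin{enumerate}
\item[(i)] The diffusion matrix is non-analytic and time dependent, and a bounded drift is allowed.
\item[(ii)] The one-time estimate is of H\"older type, which gives the optimal cost $e^{C/T}$. This improves on \cite{WZ} already for $\partial_t-\Delta+V(x,t)$ and thick sets.
\item[(iii)] Every $d>N-1$ is admitted. As far as we know, for $N\ge2$ this is new even when $A=A(x)$, $b=0$ and $V=0$.
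\end{enumerate}

Several ideas in the proof are borrowed. We measure solutions against Gaussians, including Gaussians shifted in time, as in \cite{Poon,EFV}, although we use suprema in place of integrals. The Carleman estimate is a simple one-scale variant of those in \cite{EF}. The induction on a growth index follows \cite{LM}, and lowering a Gaussian frequency by passing to smaller cubes is also the strategy of \cite{WZ}. Lemma \ref{large}(ii) is a parabolic counterpart of Logunov's simplex lemma \cite{Lo}. The new points are its proof, through the rigidity statement of Lemma \ref{rigid}, and a form of the induction that tolerates a small increase of the index at every scale.

\subsection{Plan of this paper}

Section \ref{s2} studies how a solution grows from one scale to the next. Theorem \ref{thm1} is proved in Section \ref{s3} and Theorem \ref{thm2} in Section \ref{s4}. The Appendix contains the proof of the Carleman estimate.

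\section{Some auxiliary lemmas}\label{s2}

In this section time is reversed, so that the observation takes place at $t=0$. Operators are written in the form
\[
P=\partial_t+\tr(A\nabla^2)+b\cdot\nabla+V .
\]

\subsection{Local estimates and a Carleman inequality}

We use three classical facts; see \cite[Chapters VI and VII]{Li}. First, under \eqref{hyp}, weak solutions of the equation in \eqref{eq} belong locally to $W^{2,1}_p$ for all $p<\infty$, up to the final time. They solve the equation in non-divergence form, with the additional bounded drift $\dv A$. Second, the comparison principle holds for $P$ in this class. Third, let $Pu=0$ in $B_1\times(0,1)$ in this class, with $A$ satisfying \eqref{hyp}, and let $Z'=B_{1/2}\times[0,1/2]$. Then
\begin{equation}\label{interior}
\|u\|_{W^{2,1}_p(Z')}+\sup_{Z'}(|u|+|\nabla u|)\le C\|u\|_{L^2(B_1\times(0,1))},
\end{equation}
where $C$ depends only on $N,p,\lambda$ and bounds for $b$ and $V$.

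Let $A_0$ be a constant positive definite symmetric matrix and $q(y)=A_0^{-1}y\cdot y$. Our weights are
\begin{equation}\label{weight}
g(y,\tau)=\frac{q(y-z)}{8(\tau+a)}+f(\log(\tau+a)),
\end{equation}
where $z\in\R^N$, $a\ge0$, and $f\in C^\infty(\R)$ satisfies $f''<0$.

\begin{lemma}\label{carleman}
Let $Z=B_L\times(\tau_1,\tau_2)$ with $0<\tau_1<\tau_2$. There are $\delta,C>0$, depending only on $A_0,g,Z$, with the following property. Let $\nu\ge1$ and
$\mathcal L=\nu\partial_\tau+\tr(\tilde A\nabla^2)+\tilde b\cdot\nabla+\tilde V$. Suppose that, for some symmetric matrix function $G=G(y)$,
\begin{equation}\label{small}
\|G-A_0\|_{W^{1,\infty}}+\nu^{1/2}\|\tilde A-G\|_{\infty}+\nu^{-1/2}\|\tilde b\|_{\infty}+\nu^{-3/2}\|\tilde V\|_{\infty}\le\delta,
\end{equation}
the norms being taken on $Z$. Then every $w\in W^{2,1}_2(Z)$ with compact support in $Z$ satisfies
\[
\nu^{3/2}\|e^{-\nu g}w\|_{L^2(Z)}\le C\|e^{-\nu g}\mathcal Lw\|_{L^2(Z)}.
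\]
\end{lemma}

The proof is in the Appendix.

\subsection{Rigidity of convex profiles}

Let $q$ be a positive definite quadratic form. Let $\varphi:\R^N\times(0,\infty)\to[-\infty,\infty)$ be upper semicontinuous, with
\begin{equation}\label{sub}
\varphi(y,\tau)\le C(1+|y|+\sqrt\tau)^{1/2}
\end{equation}
for some $C>0$. For $z\in\R^N$, $a\ge0$ and $\tau>0$ define
\[
\Psi(z,a,\tau):=\max_{y\in\R^N}\Big[\varphi(y,\tau)-\frac{q(y-z)}{8(\tau+a)}\Big].
\]
We call $\Psi$ a \emph{convex profile} if, for all $z$ and $a$, it is a finite convex function of $\log(\tau+a)$.

\begin{lemma}\label{rigid}
Let $\Psi$ be a convex profile and $\ell>0$. There are no affinely independent points $z_0,\dots,z_N$ and constants $c_0,\dots,c_N$ such that
\[
\Psi(z_k,0,\tau)=c_k+\ell\log\tau\qquad\text{for all }\tau\ge1,\ 0\le k\le N .
\]
\end{lemma}

\begin{proof}
Suppose there are. After an affine change of $y$, we may assume that $q(y)=|y|^2$ and $\sum_kz_k=0$. The origin is then interior to the simplex with vertices $z_k$, so there is $\eta>0$ with $\max_k y\cdot z_k\ge\eta|y|$ for all $y$.

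Fix $z$ and $a$, and let $\tau\to\infty$. If $\Psi(z,a,\tau)\ge0$, then \eqref{sub} shows that its maximizers satisfy
\begin{equation}\label{maxim}
|y|=O(\tau^{2/3}).
\end{equation}
For such $y$ we have $|y-z|^2/(\tau+a)-|y-z_0|^2/\tau\to0$. Now \eqref{maxim} holds for the maximizers of $\Psi(z_0,0,\tau)$, so $\Psi(z,a,\tau)\ge\Psi(z_0,0,\tau)-o(1)$. It therefore holds for those of $\Psi(z,a,\tau)$ too, and the reverse inequality follows. Thus
\[
\Psi(z,a,\tau)=c_0+\ell\log\tau+o(1).
\]
In particular $c_k=c_0$ for all $k$. Moreover, $\Psi(0,a,\tau)-c_0-\ell\log(\tau+a)$ is convex in $\log(\tau+a)$ and tends to $0$ at infinity. Hence it is nonnegative.

Let $y$ be a maximizer for $\Psi(0,a,\tau)$, and choose $k$ with $y\cdot z_k\ge\eta|y|$. Since $\varphi(y,\tau)\le c_0+\ell\log\tau+|y-z_k|^2/(8\tau)$, we get
\[
\ell\log\Big(1+\frac a\tau\Big)\le\frac{|y-z_k|^2}{8\tau}-\frac{|y|^2}{8(\tau+a)}
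\le\frac1{8\tau}\Big(|z_k|^2-2\eta|y|+\frac{a|y|^2}\tau\Big).
\]
By \eqref{maxim}, $a|y|/\tau\le2\eta$ for large $\tau$. Multiplying by $\tau$ and letting $\tau\to\infty$ gives $8\ell a\le\max_k|z_k|^2$. This is false for large $a$.
\end{proof}

\subsection{Gaussian maxima and their blow-up}

A \emph{normalized solution} consists of a number $\Lambda\ge1$ and a solution $u\in\bigcap_{p<\infty}W^{2,1}_p$ of $Pu=0$ on $\overline{B_1}\times[0,1/\Lambda]$, where
\begin{equation}\label{normal}
\begin{gathered}
|u|\le1,\qquad |b|^2\le\Lambda,\qquad|V|\le\Lambda^{3/2},\qquad \tfrac9{10}I\le A\le\tfrac{11}{10}I,\\
\|A(x,t)-A(y,s)\|\le|x-y|+|t-s|^{1/2}.
\end{gathered}
\end{equation}
Put $U(y,t)=\log|u(y,t)|$ for $|y|<1$, and $U(y,t)=0$ for $|y|\ge1$. For $x\in B_{1/2}$ and $0<t\le1/\Lambda$ set
\[
q_x(y):=A(x,0)^{-1}y\cdot y,\qquad
H(x,t):=\sup_{y\in\R^N}\Big[U(y,t)-\frac{q_x(y-x)}{8t}\Big].
\]
Testing with a point of $\partial B_1$ nearest to $x$, we see that $-1/t\le H(x,t)\le0$.

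\begin{lemma}\label{forward}
Let $C_1=2N+2$, $x\in B_{1/2}$ and $0<t'\le1/\Lambda$. For $y\in\R^N$ and $0\le t\le t'$,
\begin{equation}\label{fw}
U(y,t)\le H(x,t')+\frac{q_x(y-x)}{2t'+6t}+C_1+\Lambda^{3/2}t' .
\end{equation}
Consequently,
\begin{equation}\label{mono}
H(x,t)\le H(x,t')+C_1+\Lambda^{3/2}t'\qquad\text{for }0<t\le t'.
\end{equation}
\end{lemma}

\begin{proof}
Write $s=2t'+6t$, $q=q_x(y-x)$ and
\[
\Phi(y,t)=H(x,t')+q/s+(C_1/t'+\Lambda^{3/2})(t'-t).
\]
Then $\Phi(y,t)\ge\Phi(y,t')\ge U(y,t')$. So $U\le\Phi$ when $t=t'$, and $\Phi\ge0$ when $|y|\ge1$. By \eqref{normal}, both $A\nabla\Phi\cdot\nabla\Phi$ and $|\nabla\Phi|^2$ are at most $5q/s^2$. Also $\tr(A\nabla^2\Phi)\le2N/t'$, and
\[
|b\cdot\nabla\Phi|\le\tfrac15|\nabla\Phi|^2+\tfrac54\Lambda\le q/s^2+2/t' .
\]
Since $\Phi_t=-6q/s^2-C_1/t'-\Lambda^{3/2}$, it follows that $Pe^\Phi\le0$. The comparison principle gives $|u|\le e^\Phi$ in $B_1\times[0,t']$, which proves \eqref{fw}. Finally, \eqref{mono} follows because $2t'+6t\ge8t$.
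\end{proof}

Let $K\ge4$ be an integer, to be chosen in Section \ref{s3}. Define
\[
t_j:=K^{-2j}/\Lambda\quad(j\ge0),\qquad D_j(x):=H(x,t_{j-1})-H(x,t_j)\quad(j\ge1).
\]
The number $D_j(x)$ plays the role of a doubling index. A pair $(j,\nu)$ is \emph{admissible} if $j\ge1$ is an integer, $\nu\ge1$ and $2^{-j}\Lambda\le\nu\le2^j\Lambda$. For such a pair and $0<\gamma\le1$, set
\begin{gather*}
r(j,\nu):=\sqrt{\nu t_j}\le2^{-j},\\
\cR_\gamma(j,\nu):=\{x\in B_{1/2}:\ D_i(x)\le(1+\gamma)^{j-i}\nu\ \text{ for }1\le i\le j\}.
\end{gather*}
Note that $\cR_\gamma(j,\nu)\subset\cR_1(j,\nu)$.

A \emph{blow-up sequence} consists of normalized solutions $u_n$, each with its own operator and its own $\Lambda_n$, admissible pairs $(j_n,\nu_n)$ with $j_n\to\infty$, and points $x_n\in\cR_1(j_n,\nu_n)$. We often omit the index $n$ from $\Lambda,j,\nu,A,U,H,q_x$ and $r=r(j,\nu)$. After passing to a subsequence we always assume that $A(x_n,0)\to A_0$, and we write $q(y)=A_0^{-1}y\cdot y$. Define
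\begin{align*}
w_n(y,\tau)&:=e^{-H(x_n,t_j)}u_n(x_n+ry,t_j\tau),\\
\varphi_n(y,\tau)&:=\nu^{-1}\big[U(x_n+ry,t_j\tau)-H(x_n,t_j)\big].
\end{align*}
The function $\varphi_n$ is defined on $\R^N\times[0,K^{2j}]$. On each compact subset of $\R^N\times[0,\infty)$ and for large $n$, the function $w_n$ is defined and $|w_n|=e^{\nu\varphi_n}$. If $x'=x_n+rz\in B_{1/2}$, then $r^2=\nu t_j$ gives
\begin{equation}\label{scaleH}
\frac{H(x',t_j\tau)-H(x_n,t_j)}\nu=\sup_y\Big[\varphi_n(y,\tau)-\frac{q_{x'}(y-z)}{8\tau}\Big].
\end{equation}
The rescaled equation is
\[
\mathcal L_nw_n:=\nu\partial_\tau w_n+\tr(\tilde A_n\nabla^2w_n)+\tilde b_n\cdot\nabla w_n+\tilde V_nw_n=0,
\]
where $\tilde A_n,\tilde b_n,\tilde V_n$ are $A,rb,r^2V$ evaluated at $(x_n+ry,t_j\tau)$. With $G_n(y)=\tilde A_n(y,0)$, admissibility and \eqref{normal} yield
\begin{equation}\label{coef}
\begin{gathered}
\operatorname{Lip}G_n\le r,\qquad\|\tilde A_n-G_n\|\le r\sqrt{\tau/\nu},\\
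|\tilde b_n|\le K^{-j}\nu^{1/2},\qquad|\tilde V_n|\le K^{-j}\nu^{3/2}.
\end{gathered}
\end{equation}

\begin{lemma}
For every blow-up sequence,
\begin{equation}\label{growth}
\varphi_n(y,\tau)\le2(C_1+3)(1+|y|+\sqrt\tau)^{1/2}\qquad\text{on }\R^N\times[0,K^{2j}].
\end{equation}
\end{lemma}

\begin{proof}
Let $0\le m\le j$ be an integer. Summing the bounds on $D_i(x_n)$ gives
\[
H(x_n,t_{j-m})-H(x_n,t_j)\le2^m\nu .
\]
Also $\Lambda^{3/2}t_{j-m}\le\Lambda K^{-2(j-m)}\le2^m\nu$. Hence \eqref{fw} with $t'=t_{j-m}$ shows that $\varphi_n\le(C_1+3)2^m$ whenever $|y|,\sqrt\tau\le K^m$. Next, $U\le0$ and $H(x_n,t_0)\ge-\Lambda\ge-2^j\nu$, so $\varphi_n\le2^{j+1}$ everywhere.

Given $(y,\tau)$, take the least integer $m\ge0$ with $K^m\ge1+|y|+\sqrt\tau$. Since $K\ge4$, we have $2^m\le2(1+|y|+\sqrt\tau)^{1/2}$. Use the first bound if $m\le j$ and the second if $m>j$.
\end{proof}

\begin{lemma}\label{limit}
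Consider a blow-up sequence with $\nu_n\to\infty$. Let $x_n^0=x_n,x_n^1,\dots,x_n^m$ be points of $B_{1/2}$ with $(x_n^k-x_n)/r\to z_k$. Then there is a convex profile $\Psi$ such that, along a subsequence,
\[
\psi_n^k(\tau):=\frac{H(x_n^k,t_j\tau)-H(x_n,t_j)}\nu\longrightarrow\Psi(z_k,0,\tau)
\]
for every $k$ and every rational $\tau>0$.
\end{lemma}

\begin{proof}
\textit{Step 1. Construction of $\Psi$.}
By \eqref{scaleH} and \eqref{growth}, $\psi_n^k(\tau)$ is bounded above for each $\tau$. Pass to a subsequence along which $\psi_n^k(\tau)\to\psi^k(\tau)\in[-\infty,\infty)$ for all $k$ and all rational $\tau>0$. Then take the upper relaxed limit familiar from the theory of viscosity solutions:
\[
\varphi(y,\tau):=\sup\Big\{\limsup_n\varphi_n(y_n,\tau_n):\ (y_n,\tau_n)\to(y,\tau)\Big\}.
\]
It is upper semicontinuous and satisfies \eqref{sub}. For compact $\mathcal K\subset\R^N\times(0,\infty)$ and continuous $g$,
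\begin{equation}\label{relax}
\limsup_n\,\sup_{\mathcal K}(\varphi_n-g)\le\max_{\mathcal K}(\varphi-g).
\end{equation}
Let $\Psi$ be defined by $q$ and $\varphi$. We claim that
\begin{equation}\label{sandwich}
\psi^k(\tau)\le\Psi(z_k,0,\tau)\le\psi^k(\tau')\qquad\text{for rational }0<\tau<\tau'.
\end{equation}
The first inequality follows from \eqref{scaleH} and \eqref{relax}, since $q_{x_n^k}\to q$ and \eqref{growth} controls large $y$. For the second, let $(y_n,\tau_n)\to(y,\tau)$. By \eqref{scaleH} and \eqref{mono},
\[
\varphi_n(y_n,\tau_n)-\frac{q(y-z_k)}{8\tau}\le\psi_n^k(\tau_n)+o(1)\le\psi_n^k(\tau')+\frac{C_1}\nu+2^jK^{-2j}\tau'+o(1),
\]
and we let $n\to\infty$.

Since $\psi^0(1)=0$, \eqref{sandwich} shows that $\varphi(\cdot,1)\not\equiv-\infty$. So $\Psi(z,a,1)$ is finite for all $z$ and $a$.

\smallskip
\textit{Step 2. A maximum principle.}
Let $g$ be as in \eqref{weight} and $0<\tau_1<\tau_2$. We show that the maximum $m_0$ of $\varphi-g$ over $\R^N\times[\tau_1,\tau_2]$ is attained at a point with $\tau\in\{\tau_1,\tau_2\}$.

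Otherwise $m_0$ is finite, and the maximizers form a nonempty compact subset $\Sigma$ of some $Z=B_L\times(\tau_1,\tau_2)$. Take $\chi\in C_c^\infty(Z)$ equal to $1$ near $\Sigma$. Let $\mathcal K\subset Z\setminus\Sigma$ be a compact neighborhood of the support of $\nabla_{y,\tau}\chi$. By \eqref{relax} there is $\eta>0$ such that
\[
|w_n|\le e^{\nu(g+m_0-\eta)}\quad\text{on $\mathcal K$, for large $n$.}
\]
For $(y,\tau)\in Z$, the function $(Y,s)\mapsto w_n(y+Y/\nu,\tau+s/\nu)$ solves an equation to which \eqref{interior} applies uniformly in $n$. Hence
\begin{equation}\label{micro}
|w_n(y,\tau)|+\nu^{-1}|\nabla w_n(y,\tau)|\le C\nu^{\frac{N+1}2}\|w_n\|_{L^2(B_{1/\nu}(y)\times(\tau,\tau+1/\nu))}.
\end{equation}
The oscillation of $\nu g$ on these small cylinders is bounded. Therefore
\[
\mathcal L_n(\chi w_n)=\big(\nu\chi_\tau+\tr(\tilde A_n\nabla^2\chi)+\tilde b_n\cdot\nabla\chi\big)w_n+2\tilde A_n\nabla\chi\cdot\nabla w_n
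\]
is at most $C\nu e^{\nu(g+m_0-\eta)}$ in absolute value. By \eqref{coef}, Lemma \ref{carleman} applies for large $n$ and gives
\[
\|e^{-\nu g}\chi w_n\|_{L^2(Z)}\le Ce^{\nu(m_0-\eta)} .
\]
Using \eqref{micro} again, we find $\varphi_n-g\le m_0-\eta+O(\nu^{-1}\log\nu)$ on a fixed neighborhood of $\Sigma$. Thus $\varphi-g\le m_0-\eta$ on $\Sigma$, a contradiction.

\smallskip
\textit{Step 3. Convexity.}
Take $f(\xi)=\alpha\xi-\epsilon\xi^2$ in Step 2 and let $\epsilon\downarrow0$. For every $\alpha\in\R$, the function $\Psi(z,a,\tau)-\alpha\log(\tau+a)$ is then bounded above on each compact interval by the larger of its two endpoint values.

Suppose that $\Psi(z,a,\tau_0)=-\infty$. Choose an interval with endpoint $\tau_0$ and with $1$ in its interior, and let $\alpha$ tend to $+\infty$ or $-\infty$ as appropriate. This gives $\Psi(z,a,1)=-\infty$, contrary to Step 1. So $\Psi$ is finite, and the endpoint property for all $\alpha$ means that it is convex in $\log(\tau+a)$. In particular it is continuous in $\tau$. Letting $\tau\uparrow\tau'$ in \eqref{sandwich} gives $\Psi(z_k,0,\tau')\le\psi^k(\tau')$, so the two are equal.
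\end{proof}

\subsection{Passing to smaller scales}

The next two lemmas hold for all normalized solutions. Their constants depend only on $N$, $K$ and the parameters named in the statements.

\begin{lemma}\label{large}
\textup{(i)} For each $\varepsilon>0$ there is $n_1$ such that, if $(j,\nu)$ is admissible and $j,\nu\ge n_1$, then $D_{j+1}\le(1+\varepsilon)\nu$ on $\cR_1(j,\nu)$.

\textup{(ii)} There are $\gamma\in(0,1]$ and $n_2$ with the following property. Let $(j,\nu)$ be admissible, $j,\nu\ge n_2$ and $r=r(j,\nu)$. If $F\subset\cR_\gamma(j,\nu)$, $\diam F\le r$, and $D_{j+1}>\nu/(1+\gamma)$ on $F$, then $F$ lies within distance $r/K$ of an affine hyperplane.
\end{lemma}

\begin{proof}
(i) Otherwise there is a blow-up sequence with $\nu_n\to\infty$ and $D_{j+1}(x_n)>(1+\varepsilon)\nu$. By Lemma \ref{limit}, the convex function $f_0(\xi)=\Psi(0,0,K^{2\xi})$ satisfies $f_0(0)-f_0(-1)\ge1+\varepsilon$ and $f_0(1)-f_0(0)\le1$. This is impossible.

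(ii) Otherwise there are counterexamples $F_n$ with $\gamma=1/n$ and $j_n,\nu_n\ge n$. Choose $x_n^0,\dots,x_n^N\in F_n$ one after another, each at distance at least $r/K$ from the affine hull of its predecessors. Blow up at $x_n=x_n^0$. Along a subsequence, the points $(x_n^k-x_n)/r$ converge to affinely independent points $z_k\in\overline{B_1}$. By Lemma \ref{limit}, the convex functions $f_k(\xi)=\Psi(z_k,0,K^{2\xi})$ satisfy
\begin{align*}
f_k(0)-f_k(-1)&=\lim_n\nu^{-1}D_{j+1}(x_n^k)\ge1,\\
f_k(i+1)-f_k(i)&=\lim_n\nu^{-1}D_{j-i}(x_n^k)\le\lim_n(1+1/n)^i=1\qquad(i=0,1,\dots).
\end{align*}
Convexity forces $f_k$ to be affine with slope $1$ on $[-1,\infty)$. This contradicts Lemma \ref{rigid} with $\ell=1/(2\log K)$.
\end{proof}

\begin{lemma}\label{bounded}
For $\nu_*\ge1$ and $d'>N-1$ there is an integer $M\ge1$ with the following property. Let $(j,\nu)$ be admissible, $j\ge M$, $\nu\le\nu_*$ and $r=r(j,\nu)$. Let $F\subset\cR_1(j,\nu)$ satisfy $\diam F\le r$ and
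\[
U(x,0)\le H(x,t_j)-M\nu\qquad\text{for }x\in F.
\]
Then $F$ is a finite union of sets $F_i$ with $\diam F_i\le K^{-m_i}r$, where $m_i\in\{1,\dots,M\}$ and $\sum_iK^{-m_id'}\le\frac12$.
\end{lemma}

\begin{proof}
Otherwise take a counterexample $F_n$ for each $M=n$, and blow up at a point $x_n\in F_n$. We may assume that $\nu_n\to\bar\nu\in[1,\nu_*]$. By \eqref{growth}, \eqref{coef} and \eqref{interior}, a subsequence of $w_n$ converges locally uniformly on $\R^N\times[0,\infty)$, and weakly in $W^{2,1}_{2,\mathrm{loc}}$, to a function $w$ with
\[
\bar\nu\,\partial_\tau w+\tr(A_0\nabla^2w)=0,\qquad|w|\le\exp\big(C(1+|y|+\sqrt\tau)^{1/2}\big).
\]
For $z=0$ and $\tau=1$ the supremum in \eqref{scaleH} equals $0$, and by \eqref{growth} it can be restricted to a fixed ball. Hence $w(\cdot,1)\not\equiv0$. By Tychonoff's uniqueness theorem,
\[
w(y,0)=c\int_{\R^N}e^{-\bar\nu q(y-y')/4}\,w(y',1)\,dy',\qquad c>0 .
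\]
Up to a Gaussian factor and a linear change of variable, this is the Laplace transform of the nonzero function $e^{-\bar\nu q/4}w(\cdot,1)$, which has Gaussian decay. So $w_0:=w(\cdot,0)$ is real analytic and not identically zero.

Each zero of $w_0$ therefore lies on one of the countably many smooth hypersurfaces $\{\partial^\alpha w_0=0,\ \nabla\partial^\alpha w_0\ne0\}$. The compact set $\{w_0=0\}\cap\overline{B_1}$ thus has zero $d'$-dimensional measure. Cover it by finitely many open balls with diameters $K^{-m_i}$, where the $m_i$ are positive integers and $\sum_iK^{-m_id'}\le\frac12$.

By \eqref{scaleH} and \eqref{growth}, $H(x,t_j)\le H(x_n,t_j)+C\nu$ for $x\in F_n$. So $|w_n(\cdot,0)|\le e^{(C-n)\nu}$ on the set $(F_n-x_n)/r\subset\overline{B_1}$. By uniform convergence, this set lies in the union of the chosen balls for large $n$. Once also $n\ge\max_im_i$, the set $F_n$ is not a counterexample.
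\end{proof}

\section{Proof of Theorem \ref{thm1}}\label{s3}

We first bound the sublevel sets of a normalized solution. From this we deduce a local interpolation inequality, which we then sum over a lattice.

\begin{lemma}\label{sublevel}
Let $N-1<d\le N$. There are $r_0\in(0,\frac12)$ and $p,C>0$, depending only on $N$ and $d$, such that every normalized solution with $\sup_{B_{r_0}}|u(\cdot,0)|\ge e^{-\Lambda}$ satisfies
\[
\Hd\big(\{x\in B_{r_0}:\ |u(x,0)|\le e^{-\alpha\Lambda}\}\big)\le C\alpha^{-p}\qquad\text{for all }\alpha>0 .
\]
\end{lemma}

\begin{proof}
\textit{Step 1. Choice of the constants.}
There is $C_2=C_2(N)$ such that a set of diameter at most $r$ splits into at most $C_2K^N$ sets of diameter at most $r/(2K)$. If the set lies within $r/K$ of a hyperplane, then $C_2K^{N-1}$ such sets suffice. Put $d'=(d+N-1)/2$ and choose, in this order:
\begin{itemize}
\item an integer $K\ge4$ with $K^{d-d'}\ge2$ and $2^dC_2K^{N-1-d}\le\frac18$;
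\item $\gamma$ and $n_2$ from Lemma \ref{large}(ii);
\item $p\ge1$ with $2^dC_2K^{N-d}(1+\gamma)^{-p}\le\frac14$;
\item $\varepsilon>0$ with $(1+\varepsilon)^{p+N}\le2$, and $n_1$ from Lemma \ref{large}(i);
\item $\nu_0=\max\{n_1,n_2,C_1+3\}$, and $M$ from Lemma \ref{bounded} with $\nu_*=2\nu_0$;
\item an integer $j_0\ge\max\{\nu_0,M\}$, and $\Gamma>2^{M+1}$ with $(1-2^{M+1}/\Gamma)^{-p}\le2$.
\end{itemize}
Let $(j,\nu)$ be admissible with $j\ge j_0$ and $\nu\ge\nu_0$, and let $x\in\cR_\gamma(j,\nu)$. For every $m\ge1$ the pair $(j+m,(1+\varepsilon)^m\nu)$ is admissible. Applying Lemma \ref{large}(i) $m$ times gives
\begin{equation}\label{iterate}
x\in\cR_\gamma\big(j+m,(1+\varepsilon)^m\nu\big),\qquad H(x,t_j)-H(x,t_{j+m})\le2^{m+1}\nu .
\end{equation}

\smallskip
\textit{Step 2. The induction.}
Say that a set $F$ has \emph{type} $(j,\nu,\beta)$ if $(j,\nu)$ is admissible, $j\ge j_0$, $\nu\ge\nu_0$, $\beta>0$, and
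\[
F\subset\cR_\gamma(j,\nu),\qquad\diam F\le r(j,\nu),\qquad U(\cdot,0)\le H(\cdot,t_j)-\beta\ \text{ on }F.
\]
We claim that every such set satisfies
\begin{equation}\label{claim}
\Hd(F)\le r(j,\nu)^d\,(\Gamma\nu/\beta)^p .
\end{equation}
This is trivial when $\beta\le\Gamma\nu$, and in particular when $\beta\le1$. We argue by induction on $\lceil\beta\rceil$, for all $j$ and $\nu$ at once.

Let $\beta>\Gamma\nu$, $r=r(j,\nu)$ and $\beta'=\beta-2^{M+1}\nu$. Then $0<\beta'\le\beta-1$ and $(\beta/\beta')^p\le2$. It suffices to split $F$ into finitely many sets $F_i$, $i\ge1$, of types $(j_i,\nu_i,\beta')$ with
\begin{equation}\label{gain}
\sum_ir(j_i,\nu_i)^d\nu_i^p\le\tfrac12r^d\nu^p .
\end{equation}
Indeed, the induction hypothesis then gives $\Hd(F)\le\frac12r^d(\Gamma\nu/\beta')^p$, and \eqref{claim} follows.

\smallskip
\emph{Case $\nu>2\nu_0$.} Put $\nu'=\nu/(1+\gamma)$, $\nu''=(1+\varepsilon)\nu$, and
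\[
F'=\{x\in F:D_{j+1}(x)\le\nu'\},\qquad F''=F\setminus F' .
\]
The pairs $(j+1,\nu')$ and $(j+1,\nu'')$ are admissible, and $\nu',\nu''\ge\nu_0$. The radii $r(j+1,\nu')$ and $r(j+1,\nu'')$ both lie in $[r/(2K),2r/K]$.

By definition, $F'\subset\cR_\gamma(j+1,\nu')$. So $F'$ splits into at most $C_2K^N$ sets of type $(j+1,\nu',\beta')$. By Lemma \ref{large}(ii) and \eqref{iterate}, $F''$ splits into at most $C_2K^{N-1}$ sets of type $(j+1,\nu'',\beta')$. The left side of \eqref{gain} is therefore at most
\[
2^dC_2\big[K^{N-d}(1+\gamma)^{-p}+K^{N-1-d}(1+\varepsilon)^p\big]r^d\nu^p\le\tfrac12r^d\nu^p .
\]

\emph{Case $\nu\le2\nu_0$.} Since $\beta>M\nu$, Lemma \ref{bounded} provides sets $F_i$ and integers $m_i\le M$. By \eqref{iterate}, $F_i$ has type $(j+m_i,(1+\varepsilon)^{m_i}\nu,\beta')$. The left side of \eqref{gain} equals
\[
r^d\nu^p\sum_i(1+\varepsilon)^{m_i(p+d/2)}K^{-m_id}\le r^d\nu^p\sum_iK^{-m_id'}\le\tfrac12r^d\nu^p .
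\]
This proves \eqref{claim}.

\smallskip
\textit{Step 3. The initial scale.}
Put $r_0=K^{-j_0}/2$. For $x,y\in B_{r_0}$ and $0\le i\le j_0$, \eqref{fw} gives
\[
U(y,0)\le H(x,t_i)+(2r_0)^2/t_i+C_1+\Lambda^{3/2}t_i\le H(x,t_i)+(C_1+2)\Lambda .
\]
Taking the supremum in $y$ and using the hypothesis, we find
\[
-\nu_0\Lambda\le H(x,t_i)\le0 .
\]
The pair $(j_0,\nu_0\Lambda)$ is admissible, and $2r_0\le r(j_0,\nu_0\Lambda)\le1$. The last display shows that $B_{r_0}\subset\cR_\gamma(j_0,\nu_0\Lambda)$. For $\alpha\ge2\nu_0$, the set in the statement thus has type $(j_0,\nu_0\Lambda,\alpha\Lambda/2)$. By \eqref{claim}, its content is at most $(2\Gamma\nu_0/\alpha)^p$. For $\alpha<2\nu_0$ this bound is trivial.
\end{proof}

We now return to the original direction of time.

\begin{theorem}\label{local}
Let $N-1<d\le N$ and $R,\rho,h>0$. Let $u$ be a bounded weak solution of the equation in \eqref{eq} on $Q=B_{2R}(x_0)\times(T-h,T]$, with \eqref{hyp} holding on $Q$. If $\omega\subset B_R(x_0)$ and $\Hd(\omega)\ge\rho$, then
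\[
\sup_{B_R(x_0)}|u(\cdot,T)|\le e^{C(\frac1h+\Theta)}\Big(\sup_\omega|u(\cdot,T)|\Big)^\sigma\Big(\sup_Q|u|\Big)^{1-\sigma},
\]
where $C>0$ and $\sigma\in(0,1)$ depend only on $N,\lambda,d,R,\rho$.
\end{theorem}

\begin{proof}
Assume that $\sup_Q|u|=1$, and put $\Lambda_0=1/h+\Theta$. For $z\in B_R(x_0)$ let $L=A(z,T)^{1/2}$ and
\[
\tilde u(y,t)=u(z+\theta Ly,\,T-\theta^2t).
\]
Then $P\tilde u=0$ for the operator with coefficients $L^{-1}AL^{-1}$, $\theta L^{-1}(\dv A-b)$ and $-\theta^2V$. The first of these equals $I$ at the origin and has parabolic Lipschitz constant at most $\theta\lambda^{5/2}$. We can thus fix a small $\theta=\theta(N,\lambda,R)$ so that $\tilde u$ is a normalized solution for every $\Lambda\ge\Lambda_0$, and so that $\|\theta L\|\le1$.

Let $r_1=\theta\lambda^{-1/2}r_0$, so that $B_{r_1}(z)\subset z+\theta LB_{r_0}$. Put
\[
m(z)=\sup_{B_{r_1}(z)}|u(\cdot,T)|\le1 .
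\]
If $m(z)>0$, apply Lemma \ref{sublevel} with $\Lambda=\Lambda_0-\log m(z)$. It shows that the points of $B_{r_1}(z)$ where $|u(\cdot,T)|\le(e^{-\Lambda_0}m(z))^\alpha$ form a set of content at most $C\alpha^{-p}$. Given $\rho'>0$, fix $\alpha>1$ with $C\alpha^{-p}<\rho'$. Then
\begin{equation}\label{onestep}
m(z)\le e^{\Lambda_0}\Big(\sup_{\omega'}|u(\cdot,T)|\Big)^{1/\alpha}\quad\text{if }\omega'\subset B_{r_1}(z)\text{ and }\Hd(\omega')\ge\rho'.
\end{equation}
This is also true when $m(z)=0$.

Cover $B_R(x_0)$ by $n_0=n_0(N,\lambda,d,R)$ balls $B_{r_1}(z)$ with centers in $B_R(x_0)$. Take $\rho'=\min\{\rho/n_0,\Hd(B_{r_1/2})\}$, which is positive because $d\le N$. For one of the centers, say $z_*$, \eqref{onestep} applies to $\omega'=\omega\cap B_{r_1}(z_*)$. If $z,z'\in B_R(x_0)$ and $|z-z'|\le r_1/2$, it also applies to $\omega'=B_{r_1/2}(z')$ and gives $m(z)\le e^{\Lambda_0}m(z')^{1/\alpha}$. Every point of $B_R(x_0)$ is reached from $z_*$ in $n=\lceil4R/r_1\rceil$ such steps along a segment. The theorem follows with $C=n+1$ and $\sigma=\alpha^{-n-1}$.
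\end{proof}

\noindent\textbf{Proof of Theorem \ref{thm1}.}
Let $\{x_i\}$ be the lattice $RN^{-1/2}\mathbb Z^N$. The balls $B_R(x_i)$ cover $\R^N$, and the balls $B_{3R}(x_i)$ have bounded overlap. Put $h=\frac12\min\{1,T\}$, $\Lambda_0=1/h+\Theta$, and
\[
I_i=\int_{B_R(x_i)}|u(x,T)|^2\,d\mu,\qquad M_i=\sup_{B_{2R}(x_i)\times(T-h,T]}|u|^2 .
\]
By Chebyshev's inequality, the set
\[
\omega_i=\{x\in B_R(x_i):|u(x,T)|^2\le2I_i/\rho\}
\]
has $\mu(\omega_i)\ge\rho/2$. By \eqref{equi}, a set of diameter $s<1$ lies in a closed ball of $\mu$-measure at most $s^d$. Hence $\Hd(\omega_i)\ge\min\{1,\rho/2\}$. Theorem \ref{local} and H\"older's inequality now give
\begin{equation}\label{sum}
\|u(T)\|_{L^2(\R^N)}^2\le e^{C\Lambda_0}\sum_iI_i^\sigma M_i^{1-\sigma}\le e^{C\Lambda_0}\Big(\sum_iI_i\Big)^\sigma\Big(\sum_iM_i\Big)^{1-\sigma}.
\end{equation}
Bounded overlap gives $\sum_iI_i\le C\|u(T)\|^2_{L^2(\mu)}$.

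To bound $M_i$, let $\varrho=\min\{1,R\}/\Lambda_0$. Then $\varrho\|b\|_\infty\le1$, $\varrho^2\|V\|_\infty\le1$ and $\varrho^2\le h$. Applying \eqref{interior} on parabolic cylinders of radius $\varrho$, we get
\[
M_i\le C\Lambda_0^{N+2}\int_{T-2h}^T\int_{B_{3R}(x_i)}|u|^2\,dx\,dt .
\]
By \eqref{energy}, it follows that $\sum_iM_i\le e^{C(\Lambda_0+\kappa T)}\|u_0\|^2_{L^2(\R^N)}$. Insert both bounds in \eqref{sum} and note that $\Lambda_0\le2/T+3\Theta$. \qed

\section{Proof of Theorem \ref{thm2}}\label{s4}

We use the telescoping method of \cite{PW}. As in \cite{WZ}, the times are selected according to the accumulated measure of $E$, so that the constant depends on $E$ only through $|E|$.

\medskip
\noindent\textbf{Proof of Theorem \ref{thm2}.}
Put
\[
\Xi=\Theta+\kappa T,\qquad Y(t)=e^{-\lambda\kappa t}\|u(t)\|_{L^2(\R^N)},\qquad\mathcal O(t)=\|u(t)\|_{L^2(\mu_t)} .
\]
We may assume that $\int_E\mathcal O\,dt<\infty$. By \eqref{energy}, $Y$ is nonincreasing. Theorem \ref{thm1} on the interval $(s,t)$ gives
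\begin{equation}\label{two}
Y(t)\le e^{C(\Xi+\frac1{t-s})}\mathcal O(t)^\sigma Y(s)^{1-\sigma},\qquad0\le s<t,\ t\in E .
\end{equation}
Let $k>1$ be a number to be fixed below. Choose $T=l_1>l_2>\dots>0$ with $|E\cap(0,l_m)|=k^{1-m}|E|$, and set
\[
\delta_m=|E\cap(l_{m+1},l_m)|=(k-1)k^{-m}|E|,\qquad J_m=\int_{E\cap(l_{m+1},l_m)}\mathcal O\,dt .
\]
The set $E\cap(l_{m+1}+\delta_m/2,l_m)$ has measure at least $\delta_m/2$. So it contains a time $t$ with $\mathcal O(t)\le2J_m/\delta_m$. Use \eqref{two} with this $t$ and $s=l_{m+1}$. Since $Y(l_m)\le Y(t)$, we get
\[
Y(l_m)\le\big(e^{C_3(\Xi+1/\delta_m)}J_m\big)^\sigma Y(l_{m+1})^{1-\sigma},
\]
where $C_3>0$ does not depend on $k$. With $\vartheta=C_3+(1-\sigma)/\sigma$, Young's inequality yields
\[
Y(l_m)\le e^{-1/\delta_m}Y(l_{m+1})+e^{C_3\Xi+\vartheta/\delta_m}J_m .
\]
Now fix $k=1+1/\vartheta$, so that $(\vartheta+1)/\delta_m=\vartheta/\delta_{m+1}$. Then
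\[
e^{-\vartheta/\delta_m}Y(l_m)-e^{-\vartheta/\delta_{m+1}}Y(l_{m+1})\le e^{C_3\Xi}J_m .
\]
Sum over $m\ge1$. Since $Y$ is bounded, $\delta_m\to0$ and $\delta_1=|E|/(\vartheta+1)$, we obtain
\[
Y(T)\le e^{C_3\Xi+\vartheta(\vartheta+1)/|E|}\int_E\mathcal O\,dt .
\]
Multiplying by $e^{\lambda\kappa T}$ gives the theorem. \qed

\section{Appendix: Proof of Lemma \ref{carleman}}

By density we may assume that $w\in C_c^\infty(Z)$. All norms below are $L^2(Z)$ norms, $\delta\le1$, and $c,C>0$ depend only on $A_0,g,Z$. Put
\begin{gather*}
v=e^{-\nu g}w,\qquad s=\tau+a,\qquad X=2G\nabla g,\qquad W=g_\tau+G\nabla g\cdot\nabla g,\\
Sv=\dv(G\nabla v)+\nu^2Wv,\qquad Jv=v_\tau+X\cdot\nabla v+\frac N{4s}v,\\
\mathcal N^2=\nu^3\|v\|^2+\nu\|\nabla v\|^2+\nu^{-1}\|\nabla^2v\|^2 .
\end{gather*}
A direct computation gives
\[
e^{-\nu g}\big(\nu w_\tau+\dv(G\nabla w)\big)=Sv+\nu Jv+\nu\Big(\dv(G\nabla g)-\frac N{4s}\Big)v .
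\]
The last bracket vanishes when $G=A_0$, so it is $O(\delta)$ by \eqref{small}. We also have
\[
e^{-\nu g}|\nabla w|\le C(|\nabla v|+\nu|v|),\qquad
e^{-\nu g}|\nabla^2w|\le C(|\nabla^2v|+\nu|\nabla v|+\nu^2|v|).
\]
Together with \eqref{small}, these bounds imply
\begin{equation}\label{A1}
\|e^{-\nu g}\mathcal Lw-Sv-\nu Jv\|\le C\delta\mathcal N .
\end{equation}

Next let $\delta$ be small. Testing $Sv$ against $v$ gives $\|\nabla v\|^2\le C(\|Sv\|\|v\|+\nu^2\|v\|^2)$. Plancherel's theorem in $y$ gives
\[
\|\nabla^2v\|\le C\|\tr(A_0\nabla^2v)\|\le C\big(\|Sv\|+\nu^2\|v\|+\delta\|\nabla v\|+\delta\|\nabla^2v\|\big).
\]
Absorbing the last term and using $\nu\ge1$, we obtain
\begin{equation}\label{A2}
\mathcal N^2\le C\big(\|Sv\|^2+\nu^3\|v\|^2\big).
\end{equation}

Finally, $G$, $X$ and $W$ are Lipschitz, so integration by parts yields
\[
2\iint s\,Sv\,Jv=\iint\mathcal Q(\nabla v)+\nu^2\iint\mathcal M\,v^2,
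\]
where, with summation over repeated indices,
\begin{align*}
\mathcal Q(\xi)&=\Big(1-\frac N2\Big)G\xi\cdot\xi+s\,\partial_l(X_lG_{jk})\,\xi_j\xi_k-2s\,G_{jk}(\partial_jX_l)\,\xi_k\xi_l,\\
\mathcal M&=-(sW)_\tau-s\dv(WX)+\frac N2W .
\end{align*}
When $G=A_0$, we have
\[
X=\frac{y-z}{2s},\qquad sW=-\frac{q(y-z)}{16s}+f'(\log s),\qquad(\partial_\tau+X\cdot\nabla)\frac{q(y-z)}s=0 .
\]
In that case $\mathcal Q=0$ and $\mathcal M=-f''(\log s)/s\ge c$. The expressions $\mathcal Q$ and $\mathcal M$ contain at most one derivative of $G$. So under \eqref{small} we have $|\mathcal Q(\xi)|\le C\delta|\xi|^2$ and $\mathcal M\ge c-C\delta$. By \eqref{A2}, for small $\delta$,
\begin{align*}
\iint s(Sv+\nu Jv)^2&\ge\iint s(Sv)^2+2\nu\iint s\,Sv\,Jv\\
&\ge c\|Sv\|^2+c\nu^3\|v\|^2-C\delta\mathcal N^2\ge c'\mathcal N^2
\end{align*}
with $c'>0$. Combining this with \eqref{A1} and decreasing $\delta$ once more, we get $\mathcal N\le C\|e^{-\nu g}\mathcal Lw\|$. Since $\nu^{3/2}\|v\|\le\mathcal N$, the lemma follows. \qed

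\end{document}
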